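\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cay}{\operatorname{Cay}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\title[Weak amenability and coned-off Cayley graphs]{Small cancellation groups and groups hyperbolic relative to weakly amenable subgroups are weakly amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 20F65; Secondary: 20F06, 20F67, 46L07.}

\begin{abstract}
We show that a finitely generated group that is hyperbolic relative to weakly amenable subgroups is weakly amenable, which answers a question of Ozawa. In particular, weak amenability passes to free products of two groups, and the Cowling--Haagerup constant of any free product is the supremum of the constants of its factors. We also show that every finitely generated, possibly infinitely presented, classical $C'(\frac16)$-group is weakly amenable with constant $1$. This proves a conjecture of Arzhantseva and Dru\c tu.
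\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is \emph{weakly amenable} if the constant function $1$ is a pointwise limit of finitely supported functions whose Herz--Schur multiplier norms are uniformly bounded. The best bound is the \emph{Cowling--Haagerup constant} $\Lambda(G)$, an invariant of the group von Neumann algebra. It equals $1$ for amenable groups, for free groups \cite{DH}, and for groups acting properly on finite-dimensional CAT(0) cube complexes \cite{GH,Miz}. It equals $2n-1$ for lattices in $\mathrm{Sp}(n,1)$ \cite{CH}, and Ozawa proved that it is finite for all hyperbolic groups \cite{Oz08}.

In this article we establish weak amenability for two classes of groups whose Cayley graphs become hyperbolic after coning off. Gruber and Sisto \cite{GS} cone off the relators of an infinite small cancellation presentation, and also the factors if the presentation is over a free product, and obtain a hyperbolic graph. This graph is not locally finite. They compensate by showing that a sufficiently long passage through a cone must be copied by every competing path, and this gives them a WPD element. We use similar forced passages to factor kernels through Hilbert spaces.

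\subsection*{Relative hyperbolicity and free products}
Ozawa asked whether a group that is hyperbolic relative to weakly amenable subgroups is weakly amenable \cite[Introduction]{Oz08}. Guentner, Reckwerdt and Tessera treated peripheral subgroups of polynomial growth \cite{GRT}. The simplest case of the question is older, and asks whether $A*B$ is weakly amenable whenever $A$ and $B$ are. Bo\.zejko and Picardello proved this for amenable factors \cite{BP}, and Ricard and Xu for factors with constant $1$ \cite{RX}. To our knowledge, the case of larger constants has remained open; see \cite{Ver}. We answer both questions affirmatively.

\subsection*{Infinite presentations}
Finitely presented $C'(\frac16)$-groups act properly on finite-dimensional CAT(0) cube complexes \cite{Wis}, so they have constant $1$. For infinite presentations, Wise's walls still give the Haagerup property \cite{AO}, but the dual cube complex is infinite-dimensional. Arzhantseva and Dru\c tu conjectured that finitely generated, infinitely presented $C'(\frac1{10})$-groups are weakly amenable and exact \cite[Conjecture~1.4]{AD}. Exactness follows from a theorem of Sledd \cite{Sle}. We prove weak amenability under the weaker $C'(\frac16)$-condition, with the optimal constant.

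\subsection{Statement of results}

\begin{thm}\label{thm:rel}
Let $G$ be a finitely generated group that is hyperbolic relative to subgroups $H_1,\dots,H_p$. Then $G$ is weakly amenable if and only if every $H_i$ is.
\end{thm}

\begin{thm}\label{thm:free}
For every non-empty family of groups, $\Lambda(*_{i\in I}G_i)=\sup_{i\in I}\Lambda(G_i)$.
\end{thm}

Ozawa's method gives uniformly bounded multipliers supported on balls of the coned-off Cayley graph. To make their supports finite, we multiply peripheral multipliers along geodesics, as is done for free products in \cite{BP,RX}. The direct bound for the norm of this product grows with the radius of the ball. The new step is to average over many widely separated scales. At most scales, a geodesic from a given point to the identity begins with small passages through cones and then makes a very large one. The large passage is forced, and this turns the product into a block diagonal kernel whose norm is that of a single peripheral multiplier (Proposition~\ref{prop:good}).

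\begin{thm}\label{thm:sc}
Let $G$ be given by a classical $C'(\frac16)$-presentation with finitely many generators and any number of relators. Then $\Lambda(G)=1$.
\end{thm}

Here the relators play a role like that of the cones. The argument of Gruber and Sisto shows that the chain of relators crossed by a wall is forced (Lemma~\ref{lem:chain}). We deduce that each point has a bounded list of sets of walls, and that any two distant points are separated by essentially all of one such set (Proposition~\ref{prop:triangle}). This makes the semigroup of positive definite functions defined by the walls analytic in the multiplier norm.

Theorem~\ref{thm:sc} does not extend to all graphical presentations, since these can define non-exact groups \cite{Osa}. On the other hand, a finite $Gr_*(7)$-labelled graph over a free product defines a group hyperbolic relative to the factors \cite[Theorem~2.10]{GS}, so Theorem~\ref{thm:rel} applies to it when the free product is finitely generated.

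Weakly amenable, bi-exact ICC groups have strongly solid von Neumann algebras; see \cite[Theorem~1.4]{PV}. Bi-exactness is known in the following two cases by \cite{Oz06} and \cite{Oya}.

\begin{cor}
Let $G$ be a finitely generated ICC group that is hyperbolic relative to amenable subgroups or has a classical $C'(\frac1{33})$-presentation. Then the von Neumann algebra of $G$ is strongly solid.
\end{cor}

\section{Preliminaries}

\subsection{Schur multipliers}
For a kernel $k\colon A\times B\to\mathbb C$, let $\|k\|$ be the infimum of $\sup_a\|\xi(a)\|\sup_b\|\eta(b)\|$ over all factorizations $k(a,b)=\langle\xi(a),\eta(b)\rangle$ through a Hilbert space. We identify a function $\varphi$ on a group with the kernel $\varphi(x^{-1}y)$.

\begin{defi}
$\Lambda(G)$ is the infimum of all $C$ for which some net of finitely supported functions on $G$ of norm at most $C$ converges pointwise to $1$. The group is \emph{weakly amenable} if $\Lambda(G)<\infty$.
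\end{defi}

We use the following standard facts; see \cite[Appendix~D]{BO}. The norm is complete, dominates the supremum norm, and is submultiplicative for pointwise products. It is invariant under transposition. A function of one variable has its supremum norm, and a positive definite kernel with diagonal $1$ has norm $1$. Precomposing the variables with maps, or averaging them against probability measures, does not increase the norm. Direct sums of factorizations give two further rules.

\begin{itemize}
\item[(S1)] Suppose $k(a,b)=0$ unless $f(a)=g(b)$, for given maps $f$ and $g$. Then $\|k\|$ is the supremum of the norms of the blocks $f^{-1}(i)\times g^{-1}(i)$.
\item[(S2)] Let $k$ be the average of finitely many kernels of norm at most $C$. Suppose each row is non-zero in at most a proportion $\varepsilon$ of them. Then $\|k\|\leqslant C\sqrt\varepsilon$. The same holds for columns.
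\end{itemize}

By (S1), we have $\|\varphi\|\leqslant\|\varphi\|_{\ell^1}$, and extension by zero from a subgroup preserves the norm. Hence $\Lambda(G)$ is the supremum of $\Lambda$ over the finitely generated subgroups of $G$. Also, if $\lambda>\Lambda(G)$ and $F\subseteq G$ is finite, there is a finitely supported $\varphi$ with $\|\varphi\|\leqslant\lambda$ that is \emph{equal} to $1$ on $F$, because the required correction is small in $\ell^1$.

Suppose that each element of $A$ and of $B$ carries a label from a set of size $N$ and a list of at most $N$ objects. The \emph{pattern} of $(a,b)$ consists of the two labels and the set of pairs $(i,j)$ for which the $i$-th object of $a$ equals the $j$-th object of $b$.

\begin{lem}\label{lem:pattern}
There are at most $N^22^{N^2}$ patterns, and the indicator of each has norm at most $2^{N^2}$.
\end{lem}

\begin{proof}
By (S1), the indicator of an equality has norm at most $1$, so that of its negation has norm at most $2$. Multiply these.
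\end{proof}

\subsection{The coned-off Cayley graph}\label{sub:cone}
Let $G$ be as in Theorem~\ref{thm:rel}, let $S$ be a finite symmetric generating set, and let $X=\Cay(G,S)$. A \emph{cone} is a coset $P=gH_i$, together with its index $i$. The graph $Y$ is obtained from $X$ by adding, for each cone $P$, a \emph{$P$-edge} between any two distinct elements of $P$. The \emph{size} of an edge is the $d_X$-distance between its endpoints. Note that $d_Y\leqslant d_X$, and that a geodesic of $Y$ contains at most one $P$-edge for each $P$.

\begin{thm}[{\cite[Theorem~3.26 and Lemma~2.27]{Osi}}]\label{thm:osin}
For a suitable $S$ there are integers $\nu,M\geqslant1$ such that the following hold.
\begin{itemize}
\item[(i)] In a geodesic triangle of $Y$, each vertex of one side is at $d_X$-distance at most $\nu$ from a vertex of one of the other sides.
\item[(ii)] If $u,v\in P$ are joined by a path of length $\ell$ in $Y$ with no $P$-edge, then $d_X(u,v)\leqslant M\ell$.
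\end{itemize}
\end{thm}

The \emph{height} of $x$ is $h(x)=d_Y(1,x)$. Fix a geodesic $\rho_x$ of $Y$ from $x$ to $1$, and let $N(x)$ be the set of elements at $d_X$-distance at most $\nu$ from its vertices. The number of elements of $N(x)$ of any given height is uniformly bounded, and
\begin{equation}\label{eq:height}
h(x)-h(u)\leqslant d_Y(x,u)\leqslant h(x)-h(u)+2\nu\qquad(u\in N(x)).
\end{equation}
By (i), all vertices of every geodesic from $x$ to $y$ lie in $N(x)\cup N(y)$.

When we apply Lemma~\ref{lem:pattern} to a list of vertices of $Y$, we tacitly add their neighbours in $X$ and their cones to the list, and we record in the label the edges among the listed vertices. The pattern of two lists then determines the subgraph of $Y$ spanned by their union, including the type of each edge.

\subsection{Facts about small cancellation groups}\label{sub:sc}
Let $G$ be as in Theorem~\ref{thm:sc}, with Cayley graph $X$ and word metric $d$. A \emph{cell} is a cycle $r$ of $X$ labelled by a relator, and $|r|$ is its length. Cells are isometrically embedded and convex. Two distinct cells that meet do so in a path of length less than one sixth of each \cite[Lemmas~2.15 and~2.17]{GS}.

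In a reduced van Kampen diagram, faces sharing an edge map to distinct cells. If the boundary is divided into sides, we cut the $1$-skeleton into \emph{arcs} at the corners and at the vertices of degree other than $2$. We need the following consequences of Strebel's classification of bigons and triangles \cite[Theorems~35 and~43]{Str}; see also \cite[Section~3]{ACGH}. In that classification, bigons are ladders, and triangles consist of a core with boundedly many faces and up to three ladders.

\begin{thm}\label{thm:strebel}
There is a universal integer $\kappa\geqslant2$ such that the following hold for a reduced diagram $D$.
\begin{itemize}
\item[(i)] Suppose $\partial D$ consists of two reduced sides, and no arc on a side is longer than half of the face containing it. If $D$ has a face, then it has one whose boundary consists of a subpath of each side and at most one interior arc.
\item[(ii)] Suppose $\partial D$ is a geodesic triangle. Then each face has at most $\kappa$ arcs, and its edges on any one side form a path. All but at most $\kappa$ faces are \emph{ordinary}, meaning that they have at most two interior arcs and have edges on at most two sides.
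\end{itemize}
\end{thm}

Sledd proved that $G$ has Assouad--Nagata dimension at most $2$ \cite{Sle}. Thus, for every $R\geqslant1$, the group is covered by three $7R$-disjoint families of sets of diameter $O(R)$. Taking $3R$-neighbourhoods and adding singletons gives the form we use.

\begin{thm}\label{thm:sledd}
There is $A\geqslant1$ such that, for every $R\geqslant1$, there are three partitions of $G$ into sets of diameter at most $AR/2$ with the following property. Any two points at distance at most $3R$ lie in a common set of one of the partitions.
\end{thm}

\section{Multipliers on the hyperbolic space}

In this section and the next we use the notation of Subsection~\ref{sub:cone}, and geodesics are taken in $Y$.

\subsection{Radial multipliers}
Ozawa proved the following for hyperbolic graphs of bounded degree, and remarked that his argument extends to fine graphs \cite{Oz08}. We include a proof along his lines.

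\begin{prop}\label{prop:radial}
There is a constant $C$ such that $\|\one_{d_Y\leqslant n}\|\leqslant C(n+1)$ for all $n\geqslant0$ and $\|t^{d_Y}\|\leqslant C$ for all $0<t<1$. Moreover, $t^{d_Y}$ is a norm limit of functions on $G$ whose supports are bounded in $Y$.
\end{prop}

\begin{proof}
Call $(x,k),(y,l)\in G\times\N$ \emph{aligned} if $h(x)-k=h(y)-l+j$ with $j\in\{0,1\}$. Put $z=h(x)-k$. If the pair is aligned and $z\leqslant0$, then $d_Y(x,y)\leqslant k+l$.

\medskip
\noindent\textbf{Claim.} For an aligned pair with $z\geqslant1$, we have $d_Y(x,y)\leqslant k+l$ if and only if there are equal or adjacent $u\in N(x)$ and $v\in N(y)$, with heights within $6\nu+2$ of $z$, such that
\[
d_Y(x,u)+d_Y(u,v)+d_Y(v,y)\leqslant k+l.
\]

Only necessity needs proof. Let $\gamma$ be a geodesic from $x$ to $y$ and let $g=\frac12(h(x)+h(y)-d_Y(x,y))$, so that $g\geqslant z-\frac12$. Every vertex of $\gamma$ has height at least $g$. Along $\gamma$ there are equal or consecutive vertices $u\in N(x)$ and $v\in N(y)$, in this order. By \eqref{eq:height}, $h(u)+h(v)\leqslant2g+4\nu+1$. These vertices work if $g\leqslant z+2\nu$.

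Otherwise, let $u$ be the vertex of $\rho_x$ of height $z+\nu$. It is more than $\nu$ away from $\gamma$, so $u\in N(y)$. Then \eqref{eq:height} gives $d_Y(x,u)+d_Y(u,y)\leqslant h(x)+h(y)-2z\leqslant k+l$, and we take $v=u$. This proves the claim.

\medskip
Give $(x,k)$ the list of all $u\in N(x)$ with height within $6\nu+3$ of $h(x)-k$. Record in its label the integers $d_Y(x,u)-k$, which are bounded by \eqref{eq:height}, and whether $h(x)\leqslant k$. By the claim and Lemma~\ref{lem:pattern}, there are bounded Hilbert space valued maps $\xi,\eta$ such that $\langle\xi(x,k),\eta(y,l)\rangle=\one_{d_Y(x,y)\leqslant k+l}$ on aligned pairs.

If $d_Y(x,y)\leqslant n$, then exactly one decomposition $n=k+l$ gives an aligned pair. With $(e_i)$ the standard basis of $\ell^2(\Z)$, we therefore have
\[
\one_{d_Y(x,y)\leqslant n}=\sum_{j=0}^1\sum_{k+l=n}\big\langle\xi(x,k)\otimes e_{h(x)-k},\ \eta(y,l)\otimes e_{h(y)-l+j}\big\rangle .
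\]
This gives the first bound. Hence the series $t^{d_Y}=(1-t)\sum_nt^n\one_{d_Y\leqslant n}$ converges in norm, which gives the last assertion. Finally,
\[
t^{d_Y(x,y)}=(1-t)\sum_{j=0}^1\Big\langle\sum_kt^k\xi(x,k)\otimes e_{h(x)-k},\ \sum_lt^l\eta(y,l)\otimes e_{h(y)-l+j}\Big\rangle .
\]
Both inner sums are orthogonal, so the norm is at most a constant times $(1-t)/(1-t^2)\leqslant1$.
\end{proof}

\subsection{Products along geodesics}\label{sub:psi}
For each $i$, let $\varphi_i$ be a finitely supported function on $H_i$ with $\|\varphi_i\|\leqslant\lambda$, where $\lambda\geqslant1$. Give each edge of $X$ \emph{weight} $1$, and give a $gH_i$-edge from $u$ to $v$ weight $\varphi_i(u^{-1}v)$. The weight of a path is the product of the weights of its edges.

Fix $n$. If $d_Y(x,y)\leqslant n$, let $\psi(x,y)$ be the average weight of the finitely many geodesics from $x$ to $y$. Otherwise let $\psi(x,y)=0$. This kernel is invariant, and it is finitely supported as a function on $G$.

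\begin{lem}\label{lem:psi}
The norm of $\psi$ is bounded in terms of $Y$, $n$ and $\lambda$ only.
\end{lem}

\begin{proof}
Give $x$ the list of all $u\in N(x)$ with $d_Y(x,u)\leqslant n$, beginning with $x$. The pattern of $(x,y)$ determines whether $d_Y(x,y)\leqslant n$. If so, it determines all geodesics from $x$ to $y$ as sequences of list positions and edge types.

For a fixed pattern, the weight of a given edge is $1$ or $\varphi_i(u^{-1}v)$, where each of $u$ and $v$ is a function of $x$ alone or of $y$ alone. After extending $\varphi_i$ by zero, this is a kernel of norm at most $\lambda$. So on each pattern $\psi$ agrees with a kernel of norm at most $\lambda^n$. Now apply Lemma~\ref{lem:pattern}.
\end{proof}

\section{The first large cone}

We now remove the dependence on $n$ from Lemma~\ref{lem:psi}, and prove Theorems~\ref{thm:rel} and~\ref{thm:free}.

\subsection{Good points}
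Assume that the $H_i$ are weakly amenable. Fix $\lambda>\max(1,\Lambda(H_1),\dots,\Lambda(H_p))$ and integers $n,L\geqslant1$. Given a scale $a\geqslant1$, put
\[
a'=(2L+\nu)a+\nu+M(6L+n).
\]
Choose the $\varphi_i$ so that $\varphi_i(g)=1$ whenever $d_X(1,g)\leqslant a'$, and so that every geodesic between points at $d_X$-distance at most $a'$ has weight $1$. This only requires the value $1$ on a finite set. Let $\psi$ be the resulting function. Let $b_0$ be $n$ times the largest size of an edge of non-zero weight, and put
\[
\ell=La+L+b_0+\nu,\qquad b=3M\ell .
\]

Call an edge \emph{large} if its size exceeds $a$. Such an edge belongs to a cone. Let $e(x)$ be the first large edge of $\rho_x$, and let $s(x)$ be the height of its initial vertex. If there is no large edge, put $s(x)=-\infty$. Given $\theta\in\Z/L\Z$, let $\tau(x)$ be the largest integer that is at most $h(x)$ and congruent to $\theta$.

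\begin{defi}
The point $x$ is \emph{good} for $(a,\theta)$ if $h(x)>\tau(x)+n+\nu$ and one of the following holds.
\begin{itemize}
\item $s(x)<\tau(x)-\nu$. In this case we put $P(x)=*$.
\item $s(x)>\tau(x)+\nu+1$, and $e(x)$ has size greater than $b$. In this case $P(x)$ is the cone of $e(x)$.
\end{itemize}
\end{defi}

In the second case, let $\mu_x(u)$ be the proportion of the shortest paths from $x$ to $P(x)$ that end at $u$. There are finitely many such paths, by Theorem~\ref{thm:osin}(ii). For good $x$ and $y$, define
\[
K(x,y)=\begin{cases}
1&\text{if }P(x)=P(y)=*,\\
\sum_{u,v}\mu_x(u)\mu_y(v)\varphi_i(u^{-1}v)&\text{if }P(x)=P(y)=gH_i,\\
0&\text{if }P(x)\ne P(y).
\end{cases}
\]
Put $K=0$ on all other pairs. By (S1), $\|K\|\leqslant\lambda$.

\begin{prop}\label{prop:good}
If $x$ and $y$ are good and $d_Y(x,y)\leqslant n$, then $\psi(x,y)=K(x,y)$.
\end{prop}

\begin{proof}
The heights of $x$ and $y$ differ by at most $n$, so goodness gives $\tau(x)=\tau(y)$. Call this number $\tau$.

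\medskip
\noindent\textbf{Claim 1.} The equality holds if $P(x)=P(y)=*$.

If $\tau\leqslant0$, then neither $\rho_x$ nor $\rho_y$ has a large edge, and $d_X(x,y)\leqslant2La$. If $\tau>0$, consider the vertex of $\rho_x$ of height $\tau$. A geodesic from $x$ to $y$ stays above height $\tau+\nu$. So this vertex is within $d_X$-distance $\nu$ of a vertex of $\rho_y$, which has height at least $\tau-\nu$. No large edge precedes either vertex, whence $d_X(x,y)\leqslant(2L+\nu)a+\nu$. In both cases $\psi(x,y)=1$.

\medskip
\noindent\textbf{Claim 2.} The equality holds if $P(x)=P(y)$ is a cone $P$.

Let $u_0$ and $v_0$ be the initial vertices of $e(x)$ and $e(y)$. The subpath of $\rho_x$ from $x$ to $u_0$ has length at most $L$ and no $P$-edge, and so does every shortest path from $x$ to $P$. Thus each $u$ in the support of $\mu_x$ satisfies $d_X(u,u_0)\leqslant2ML$, and hence $d_X(x,u)\leqslant a'$. The same holds for $y$. In particular, shortest paths from $x$ to $P$ and from $P$ to $y$ have weight $1$.

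Suppose some geodesic from $x$ to $y$ has no $P$-edge. Then $d_X(u_0,v_0)\leqslant M(2L+n)$. It follows that $d_X(x,y)\leqslant a'$, and that $d_X(u,v)\leqslant a'$ on the support of $\mu_x\times\mu_y$. Both sides of the equality are then $1$.

Otherwise every geodesic from $x$ to $y$ has a $P$-edge, so $d_Y(x,y)=d_Y(x,P)+1+d_Y(P,y)$. The geodesics are then exactly the concatenations of a shortest path from $x$ to $P$, a $P$-edge, and a shortest path from $P$ to $y$. Their average weight is $K(x,y)$.

\medskip
\noindent\textbf{Claim 3.} If $P(x)\ne P(y)$, then $\psi(x,y)=0$.

Suppose not. Then some geodesic $\gamma$ between $x$ and $y$ has $d_X$-diameter at most $b_0$. By symmetry we may assume that $P=P(x)$ is a cone. Let $e(x)$ run from $u$ to $u'$. Since $d_X(x,u')>b-La>b_0+\nu$, the vertex $u'$ is not within $d_X$-distance $\nu$ of $\gamma$. It is therefore within $d_X$-distance $\nu$ of a vertex $w$ of $\rho_y$, and $h(w)\geqslant s(x)-1-\nu>\tau$.

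Let $\pi$ be the path that follows a geodesic of $X$ from $u$ to $y$, then $\rho_y$ to $w$, and then a geodesic of $X$ to $u'$. Its length is at most $\ell$. By Theorem~\ref{thm:osin}(ii), it has a $P$-edge $f$, which lies on $\rho_y$ and is unique. Apply the same theorem to the two remaining parts of $\pi$. This shows that $f$ has size greater than $b-2M\ell\geqslant a$.

So $e(y)$ exists, and it is either $f$ or an earlier edge of $\rho_y$. In particular $s(y)>\tau$. As $y$ is good, $e(y)$ has size greater than $b$, and $Q=P(y)$ is a cone. Since $Q\ne P$, the edge $e(y)$ comes before $f$. Follow $\pi$ to the initial vertex of $f$, and return to $u$ by at most one $P$-edge. This closed path has length at most $\ell$, and $e(y)$ is its only $Q$-edge. Thus $e(y)$ has size at most $M\ell$, a contradiction.
\end{proof}

\subsection{Averaging over scales}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
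Weak amenability passes to subgroups. For the converse, we show that
\begin{equation}\label{eq:main}
\Lambda(G)\leqslant\lambda\sup_{0<t<1}\|t^{d_Y}\|.
\end{equation}
Let $m$ be a function on $G$ of finite norm supported in $\{d_Y\leqslant n\}$. By Proposition~\ref{prop:radial}, it suffices to approximate $m$ pointwise by finitely supported functions of norm at most $(\lambda+o(1))\|m\|$.

Given $L$, carry out the construction above $L^2$ times. Start with $a_1=1$. From $a_j$, obtain $\psi_j$ and the number $b$, and let $a_{j+1}$ be that number. Write $K_{j,\theta}$ for the kernel associated to $(a_j,\theta)$.

Fix $x$. For each $j$, the inequality $h(x)>\tau(x)+n+\nu$ fails for at most $n+\nu+1$ values of $\theta$. Also, $\tau(x)-\nu\leqslant s(x)\leqslant\tau(x)+\nu+1$ holds for at most $2\nu+2$ values of $\theta$. If $x$ fails to be good for any other reason, then one of the first $L$ edges of $\rho_x$ has size in $(a_j,a_{j+1}]$. This happens for at most $L$ values of $j$. Hence the proportion of pairs $(j,\theta)$ for which $x$ is not good is at most
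\[
\varepsilon_L=(n+3\nu+4)/L.
\]

By Lemma~\ref{lem:psi} and Proposition~\ref{prop:radial}, the kernel $\psi_j-\one_{d_Y\leqslant n}K_{j,\theta}$ has norm at most a constant $C'$ that is independent of $L$, $j$ and $\theta$. By Proposition~\ref{prop:good}, it vanishes when both arguments are good. Split it into the part where $x$ is not good and the part where $x$ is good and $y$ is not. If $\overline\psi$ and $\overline K$ denote the averages over $(j,\theta)$, then (S2) gives
\[
\|\overline\psi-\one_{d_Y\leqslant n}\overline K\|\leqslant2C'\sqrt{\varepsilon_L}.
\]
Since $m\one_{d_Y\leqslant n}=m$, we obtain $\|m\overline\psi\|\leqslant(\lambda+2C'\sqrt{\varepsilon_L})\|m\|$. The function $m\overline\psi$ on $G$ is finitely supported, and it equals $m$ on the $d_X$-ball of radius $L$. Let $L\to\infty$.
\end{proof}

\subsection{The free product case}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
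Each factor is a subgroup, which gives one inequality. For the other, note that every finitely generated subgroup lies in a free product of finitely generated subgroups of finitely many factors. So we may assume that there are finitely many factors, all finitely generated and weakly amenable.

Let $S$ be a union of generating sets of the factors. Theorem~\ref{thm:osin} holds for this $S$ by the normal form theorem, and $d_Y$ is the syllable length. This is half the distance in the tree that joins each group element to the cones containing it. Hence $t^{d_Y}$ is positive definite and has norm $1$. Now apply \eqref{eq:main}.
\end{proof}

\section{Infinitely presented small cancellation groups}

We use the notation of Subsection~\ref{sub:sc}, and geodesics are now taken in $X$. Replace each generator by a product of two new generators. This preserves the $C'(\frac16)$-condition and replaces $G$ by its free product with a free group. We may therefore assume that $G$ is infinite and that all cells have even length.

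Following \cite{Wis}, a \emph{wall} is a class of the equivalence relation on edges generated by being opposite in a cell. Each cell has an even number of edges in each wall, and hence so does each closed path. A wall thus divides $G$ into two sides. Let $W(x,y)$ be the set of walls separating $x$ from $y$, and put $\delta(x,y)=|W(x,y)|\leqslant d(x,y)$. For $s>0$, the function $e^{-s\delta}$ is positive definite. We will show that it is a norm limit of finitely supported functions.

\subsection{Walls along a geodesic}
A \emph{chain} consists of cells $r_1,\dots,r_k$ with $r_j\ne r_{j+1}$ and edges $e_0,\dots,e_k$ such that $e_{j-1}$ and $e_j$ are opposite in $r_j$. Distinct edges of a wall are joined by a chain. The next lemma is a form of Wise's convexity theorem for carriers of walls \cite{Wis}. We prove it by the method of \cite[Lemma~4.5]{GS}.

\begin{lem}\label{lem:chain}
Every geodesic $\gamma$ from a vertex of $r_1$ to a vertex of $r_k$ is a concatenation $\gamma_1\cdots\gamma_k$ with $\gamma_j\subseteq r_j$. The cells of a chain are pairwise distinct.
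\end{lem}

\begin{proof}
Among the paths $\sigma=\sigma_1\cdots\sigma_k$ with $\sigma_j\subseteq r_j$ and the same endpoints as $\gamma$, minimize first the area of a diagram $D$ for $\sigma\gamma^{-1}$ and then the length of $\sigma$. For $1<j<k$, the path $\sigma_j$ joins two subpaths of $r_j$ that have length less than $|r_j|/6$ and contain opposite edges. So $|\sigma_j|>|r_j|/6$. By minimality, $D$ and $\sigma$ are reduced.

A face with an edge on $\sigma_j$ does not map to $r_j$, since otherwise we could push $\sigma_j$ across it. So a subpath of $\sigma$ on a face $\Pi$ contains no entire $\sigma_j$ with $1<j<k$. It therefore has edges in at most two of the $\sigma_j$, and its length is less than $|\partial\Pi|/3$. A subpath of $\gamma$ on $\Pi$ has length at most $|\partial\Pi|/2$.

If $D$ had a face, Theorem~\ref{thm:strebel}(i) would give one with $|\partial\Pi|<(\frac13+\frac12+\frac16)|\partial\Pi|$. Hence $D$ has no face, and $\sigma=\gamma$. For the last assertion, apply this to a subchain with equal first and last cells and to a trivial geodesic.
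\end{proof}

Let $\gamma$ be a geodesic. For a cell $r$, let $I_r=\gamma\cap r$. If it is non-empty, it is a path of length at most $|r|/2$. Call an edge of $\gamma$ \emph{simple} if its wall contains no other edge of $\gamma$. Part (a) of the next lemma is the linear separation property of Arzhantseva and Osajda \cite{AO}.

\begin{lem}\label{lem:walls}
Let $\gamma$ be a geodesic and let $b>0$.
\begin{itemize}
\item[(a)] At least a third of the edges of $\gamma$ are simple. Hence $\delta\geqslant d/3$.
\item[(b)] If $|I_r|\geqslant b$ for some cell $r$, then some cell contains a subpath of $\gamma$ of length at least $b/22$ consisting of simple edges.
\item[(c)] If $|I_r|<b$ for all cells $r$, then for each vertex $p$ of $\gamma$ at most $2b$ walls contain edges of $\gamma$ on both sides of $p$.
\end{itemize}
\end{lem}

\begin{proof}
Call $r$ \emph{long} if $s_r=|I_r|-|r|/3$ is positive. Its \emph{ends} are the longest initial and terminal subpaths of $I_r$ of length less than $s_r$. Note that $s_r\leqslant|r|/6$.

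Suppose a chain joins distinct edges $e$ and $e'$ of $\gamma$. It has at least two cells, because a geodesic contains no two opposite edges of a cell. By Lemma~\ref{lem:chain}, $\gamma$ runs in $r_1$ from $e$ to $r_1\cap r_2$. Counting $e$, this takes more than $|r_1|/3+1$ edges. So every non-simple edge lies in an end of a long cell.

If $r$ is long, then $I_r$ lies in no other cell. So any other long cell meets $I_r$ in an initial or terminal subpath of length less than $|r|/6$. Remove these subpaths and the ends from $I_r$. What remains is a path of more than $s_r$ simple edges, and these paths are edge-disjoint for distinct long cells. This proves (a).

For (b), we are done if some $s_{r'}$ is at least $b/20$, so assume otherwise. An edge of $\gamma$ lies in at most two long cells, since among three subpaths with a common edge one is covered by the other two. Every long cell with an edge in $I_r$ contains the first or last edge of $I_r$. So at most eight ends have an edge in $I_r$. Removing them leaves more than $b/2$ simple edges in at most nine paths.

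For (c), let $f$ be the edge of $\gamma$ following $p$, and consider a wall as in the statement. By Lemma~\ref{lem:chain}, $f$ lies in a cell $r$ of the corresponding chain. Each of the two chain edges of $r$ lies in $I_r$, or in a subpath of $r$ that meets $I_r$ and has length less than $|r|/6$. Thus both lie in a fixed subpath of $r$ of length less than $|I_r|+|r|/3$. It follows that $t_r=|I_r|-|r|/6$ is positive, and that $r$ accounts for at most $t_r$ walls.

The paths $I_r$ with $f\subseteq r$ and $t_r>0$ are pairwise non-nested. Order them by their starting points. The path after $I_r$ starts more than $t_r$ edges later than $I_r$, because the two overlap in fewer than $|r|/6$ edges. So $\sum t_r$ is at most the length of their union, which is at most $2b$.
\end{proof}

\subsection{Walls across a triangle}

\begin{prop}\label{prop:triangle}
Given $A\geqslant1$ and $0<\varepsilon\leqslant\frac1{12}$, there is $c>0$ with the following property. Let $R\geqslant1$ be an integer and suppose $d(x,y)\geqslant3R$. Let $\alpha$ and $\beta$ be geodesics of length at most $AR$ from $x$ and $y$ to a point $o$. Then, after possibly exchanging $(x,\alpha)$ and $(y,\beta)$, one of the following holds.
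\begin{itemize}
\item[(1)] Let $x_R$ be the vertex of $\alpha$ at distance $\min(R,|\alpha|)$ from $x$. Then $W(x,x_R)$ has at least $R/4$ elements, and at most $\varepsilon R$ of them lie outside $W(x,y)$.
\item[(2)] Some subpath of $\alpha$ of length at least $cR$ has its edges in pairwise distinct walls, all of which lie in $W(x,y)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\gamma$ be a geodesic from $x$ to $y$, and let $D$ be a reduced diagram for the triangle. Put $b=\varepsilon R/(2\kappa+8)$. We make two observations.

First, an ordinary face with an edge on $\gamma$ has more than a sixth of its boundary on $\gamma$, and it has an edge on $\alpha\cup\beta$. Indeed, less than a third of its boundary is interior, and at most half lies on any one side.

Second, suppose $p$ precedes $q$ on $\gamma$. Then
\begin{equation}\label{eq:order}
d(p,\beta)\leqslant\eta\ \text{ and }\ d(q,\alpha)\leqslant\eta\quad\Longrightarrow\quad d(p,q)\leqslant2\eta.
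\end{equation}
To see this, add $d(x,o)-d(x,p)\leqslant d(p,o)\leqslant d(y,o)-d(y,p)+2\eta$ to the symmetric inequality for $q$.

\medskip
\noindent\textbf{Claim 1.} If $|I_r|<b$ for all cells $r$, then (1) holds.

Ordinary faces with an edge on $\gamma$ have perimeter less than $6b$. The other faces contain at most $\kappa b$ edges of $\gamma$, and edges of $\gamma$ on no face lie on $\alpha\cup\beta$. So every vertex of $\gamma$ is within $\eta=(\kappa+3)b$ of $\alpha\cup\beta$.

Let $p$ and $q$ be the vertices of $\gamma$ at distance $R$ from $x$ and from $y$. Since $d(p,q)\geqslant R>2\eta$, by \eqref{eq:order} and symmetry we may assume that $d(p,\alpha)\leqslant\eta$. Then $d(p,x_R)\leqslant2\eta$. Lemma~\ref{lem:walls}(a) and (c) give
\[
|W(x,x_R)|\geqslant R/3-2\eta\geqslant R/4,\qquad|W(x,x_R)\setminus W(x,y)|\leqslant2\eta+2b=\varepsilon R.
\]

\medskip
\noindent\textbf{Claim 2.} If $|I_r|\geqslant b$ for some cell, then (2) holds.

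Let $I$ be a path of simple edges given by Lemma~\ref{lem:walls}(b), and let $r$ now be a cell containing it. An ordinary face with an edge in $I$ either maps to $r$ or extends beyond $I$ along $\gamma$. There are at most two faces of each kind. So at most $\kappa+4$ faces have edges in $I$. By \eqref{eq:order} with $\eta=0$, each of the remaining subpaths of $I$ is a subpath of $\alpha$ followed by a subpath of $\beta$.

Thus $I$ has a subpath $J$ of length at least $w_0=b/(22(3\kappa+14))$ that lies on $\alpha$, on $\beta$, or on a single face. Put
\[
w_*=\frac{w_0}{(2\kappa)^{\kappa+1}},\qquad N=\frac{3AR}{w_*},\qquad c=\frac{w_*}{\kappa NR}.
\]
The numbers $N$ and $c$ do not depend on $R$, and $cR\leqslant w_*$. We may assume that $J$ lies on a face.

From each edge of $J$, follow the \emph{track} in $D$ that crosses faces to opposite edges until it reaches the boundary. Tracks map to chains, so they visit no face twice. They end on $\alpha\cup\beta$, because the edges of $J$ are simple. A \emph{bundle} is a set of consecutive tracks that have so far crossed the same arcs, and its \emph{width} is their number. A bundle of width at least $cR$ reaching the boundary gives (2). Suppose there is none.

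On crossing a face, a bundle splits into at most $\kappa$ bundles. Start with $J$ and always follow the widest bundle that does not end. Call a crossing \emph{special} if it is the first one or the face is not ordinary. There are at most $\kappa+1$ special crossings. At any other crossing we enter through one of at most two interior arcs, and we cannot leave through the same arc. So at most one bundle continues, and the width drops by less than $\kappa cR$.

The ordinary faces have total perimeter at most $\frac32|\partial D|\leqslant6AR$. So while the width is at least $w_*$, we cross at most $N$ of them, and the non-special crossings lose at most $N\kappa cR=w_*$ in total. By induction, the width is at least $2w_0/(2\kappa)^i$ just after the $i$-th special crossing, and it stays at least $w_0/(2\kappa)^i\geqslant w_*$ until the next one. The bundle therefore never ends, although tracks are finite. This is a contradiction.
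\end{proof}

\subsection{Analyticity}
Fix $0<t<1$. For $a\in[t,1]$, put
\[
\omega(a)=t+\frac{(a-t)^2+t(1-a)^2}{1-t}.
\]
This function is convex, with $\omega(1)=1$ and $\omega(t)=1-(1-t)^2$. Hence $\omega<1$ on $[t,1)$.

\begin{lem}\label{lem:damping}
Let $B\subseteq G$ be finite. For $x\in B$, let $\theta_x$ and $\theta'_x$ be finitely supported functions from the set of walls to $[0,1]$. Then on $B\times B$ we have
\[
t^{\delta(x,y)}\prod_{w\notin W(x,y)}t^{\theta_x(w)+\theta'_y(w)}=\langle\xi(x),\eta(y)\rangle,
\]
where $\|\xi(x)\|^2=\prod_w\omega(t^{\theta_x(w)})$ and $\|\eta(y)\|^2=\prod_w\omega(t^{\theta'_y(w)})$.
\end{lem}

\begin{proof}
Only finitely many walls contribute, so by taking tensor products it suffices to treat one. Write $a=t^{\theta_x(w)}$ and $a'=t^{\theta'_y(w)}$. The factor of $w$ is $t+\one_{w\notin W(x,y)}(aa'-t)$, and
\[
(1-t)(aa'-t)=(a-t)(a'-t)-t(1-a)(1-a').
\]
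Let $f_x$ be the standard basis vector of $\R^2$ indexed by the side of $w$ containing $x$. In $\R\oplus(\R^2\otimes\R^2)$, take
\[
\xi(x)=\sqrt t\oplus f_x\otimes\frac{(a-t,\ \sqrt t(1-a))}{\sqrt{1-t}},\qquad
\eta(y)=\sqrt t\oplus f_y\otimes\frac{(a'-t,\ -\sqrt t(1-a'))}{\sqrt{1-t}}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:decay}
Given $t$ and $A$, there are $C,c'>0$ with the following property. Let $R\geqslant1$ be an integer, and let $B\subseteq G$ have diameter at most $AR$. Then some kernel on $B\times B$ of norm at most $Ce^{-c'R}$ agrees with $t^\delta$ on all pairs at distance at least $3R$.
\end{prop}

\begin{proof}
Since $\|t^\delta\|=1$, we may assume that $R$ is large. Let $\omega_0<1$ be the maximum of $\omega$ on $[t,\sqrt t]$. Choose $\varepsilon\leqslant\frac1{12}$ so small that
\[
\zeta=\varepsilon\big(\log(1/\varepsilon)+3At^{-1/2}\big)\quad\text{satisfies}\quad e^{2\zeta}\omega_0^{1/8}<1.
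\]
Let $c$ be given by Proposition~\ref{prop:triangle}. Put $q=\lfloor cR/2\rfloor\geqslant cR/4$ and $m=\lceil4A/c\rceil$.

Fix $o\in B$ and geodesics $\alpha_x$ from each $x\in B$ to $o$. We define sets of walls $U_0(x),\dots,U_m(x)$. Let $U_0(x)=W(x,x_R)$ if this set has at least $R/4$ elements, and let it be any set of $R$ walls otherwise. Cut $\alpha_x$ into consecutive subpaths of length $q$, discarding the remainder. For $i\geqslant1$, let $U_i(x)$ be the set of walls of the $i$-th subpath if that subpath exists and meets $q$ walls. Otherwise let it be any set of $q$ walls.

Put $k_i(x,y)=|U_i(x)\setminus W(x,y)|$, and define
\[
Q(k)=\sum_{0\leqslant j\leqslant\varepsilon R}\binom kj(t^{-1/2}-1)^j,\qquad F_0=t^{k_0/2}Q(k_0),\qquad F_i=t^{k_i/(2m)}\quad(i\geqslant1).
\]
Let $F'_i(x,y)=F_i(y,x)$. By the binomial theorem, $F_0=1$ where $k_0\leqslant\varepsilon R$. Also $F_i=1$ where $k_i=0$. So by Proposition~\ref{prop:triangle}, one of the $F_i$ or $F'_i$ equals $1$ at every pair at distance at least $3R$. At such pairs, $t^\delta$ agrees with
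\begin{equation}\label{eq:expand}
t^\delta\Big(1-\prod_{i=0}^m(1-F_i)(1-F'_i)\Big).
\end{equation}

We first bound $Q(k_0)$. Let $\iota_w(x)=\one_{w\in W(o,x)}$. Then
\[
k_0(x,y)=\sum_{w\in U_0(x)}(1-\iota_w(x))+\sum_{w\in U_0(x)}(2\iota_w(x)-1)\iota_w(y).
\]
Since $|U_0(x)|\leqslant R$ and $|W(o,y)|\leqslant AR$, we get $\|k_0\|\leqslant2AR$. By submultiplicativity,
\[
\|Q(k_0)\|\leqslant\sum_{j\leqslant\varepsilon R}\frac{(3ARt^{-1/2})^j}{j!}\leqslant\varepsilon^{-\varepsilon R}\exp(3ARt^{-1/2}\varepsilon)=e^{\zeta R}.
\]

Now expand \eqref{eq:expand} into fewer than $4^{m+1}$ terms. Each is $\pm t^\delta$ times a non-empty product of distinct factors $F_i$ and $F'_i$. Up to sign and at most two factors coming from $Q$, it is a kernel as in Lemma~\ref{lem:damping}. Here $F_0$ contributes $\frac12\one_{U_0(x)}$ to $\theta_x$, and $F_i$ contributes $\frac1{2m}\one_{U_i(x)}$, so $\theta_x\leqslant1$. The primed factors contribute to $\theta'_y$ in the same way.

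A term containing $F_0$ or $F'_0$ has norm at most $e^{2\zeta R}\omega_0^{R/8}$. Any other term has no factor coming from $Q$. Its norm is at most $\omega_1^{q/2}$, where $\omega_1<1$ is the maximum of $\omega$ on $[t,t^{1/(2m)}]$. Both bounds decay exponentially in $R$.
\end{proof}

We conclude by analytic continuation, a device used for uniformly bounded representations in \cite{DH,GH}.

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
Fix $s>0$ and let $t=e^{-s}$. Let $\chi_R$ be the indicator of the pairs that lie in a common set of one of the three partitions of Theorem~\ref{thm:sledd}. By (S1) and inclusion--exclusion, $\|\chi_R\|\leqslant7$. Pointwise,
\[
1=\chi_1+\sum_{R=1,2,4,\dots}(\chi_{2R}-\chi_R).
\]

Let $E_1,\dots,E_6$ be the indicators of the equivalence relations defined by the partitions for $R$ and $2R$. Then $\chi_{2R}-\chi_R=\sum_iE_iu_i$, where
\[
u_i=(\chi_{2R}-\chi_R)\prod_{l<i}(1-E_l).
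\]
The $u_i$ have uniformly bounded norms and vanish on pairs at distance at most $3R$.

On a class $B$ of $E_i$ with a base point $o$, we have $\delta(x,y)=\delta(o,x)+\delta(o,y)-2|W(o,x)\cap W(o,y)|$. So $\delta$ has norm at most $4AR$ on $B\times B$. Proposition~\ref{prop:decay} and (S1) now give a constant $C_1$ such that, for all $j\geqslant0$,
\[
\|\delta^jt^\delta(\chi_{2R}-\chi_R)\|\leqslant C_1(4AR)^je^{-c'R}\leqslant C_1\,j!\,(8A/c')^je^{-c'R/2}.
\]
In the same way, $\|\delta^jt^\delta\chi_1\|\leqslant7(4A)^j$. Summing over $R$, we obtain $\|\delta^je^{-s\delta}\|\leqslant C_s^{j+1}j!$ for some constant $C_s$.

Therefore the series $e^{-s'\delta}=\sum_j(s-s')^j\delta^je^{-s\delta}/j!$ converges in norm for $s'$ near $s$. So $s\mapsto e^{-s\delta}$ is a real analytic map from $(0,\infty)$ to the Banach space $\mathcal B$ of functions on $G$ of finite norm.

Let $\mathcal B_0$ be the closure in $\mathcal B$ of the finitely supported functions. Since $\delta\geqslant d/3$ and $G$ is finitely generated, $e^{-s\delta}$ lies in $\ell^1(G)\subseteq\mathcal B_0$ for large $s$. The induced analytic map to $\mathcal B/\mathcal B_0$ thus vanishes on a half-line, and hence everywhere. So $e^{-s\delta}\in\mathcal B_0$ for every $s>0$. These functions have norm $1$ and tend pointwise to $1$ as $s\to0$. Hence $\Lambda(G)=1$.
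\end{proof}

\end{document}
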